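\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{conjecture}[proposition]{Conjecture}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}

\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
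\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hbf}{\mathbf{H}}
\newcommand{\hL}{\mathfrak{h}}
\newcommand{\kL}{\mathfrak{k}}
\newcommand{\lL}{\mathfrak{l}}
\newcommand{\pL}{\mathfrak{p}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}

\begin{document}

\title[Period images in flag manifolds]{Period images in flag manifolds and Griffiths' boundedness conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we disprove Griffiths' conjecture that the periods of an algebraic family can be simultaneously normalized so as to lie in a bounded domain. For arithmetic monodromy, we show that the image of the lifted period map lies in an affine chart of the flag manifold if and only if the variation is of Hermitian type. This decides the question for every universal family of hypersurfaces. For infinitely many of these families, including quintic surfaces, we show that the image carries no non-constant bounded holomorphic function at all. We also give two obstructions which apply to thin monodromy groups.
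\end{abstract}

\maketitle

\section{Introduction}

Suppose $S$ is a smooth connected quasi-projective variety carrying a polarized integral variation of Hodge structure of weight $n$. Let $(V_{\Zb},Q)$ be the fiber over a base point, let $V = V_{\Zb} \otimes \Cb$, and let $\Gamma \leq \Aut(V_{\Zb},Q)$ be the monodromy group. Parallel transport of the Hodge filtration defines an equivariant holomorphic map
\begin{align*}
\Phi : \wt{S} \rightarrow \Fc
\end{align*}
from the universal cover of $S$ to the flag manifold $\Fc$ of all decreasing filtrations $F=(F^p)$ of $V$ with the appropriate dimensions $f^p = \dim F^p$. We call
\begin{align*}
X := \Phi(\wt{S}) \subset \Fc
\end{align*}
the \emph{period image}. The subject of this paper is whether $X$ is bounded.

\subsection{Simultaneous normalization}

An \emph{affine chart} of $\Fc$ is a set of the form
\begin{align*}
\Ab_E = \{ F \in \Fc : F^p \oplus E_p = V \text{ for all } p\},
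\end{align*}
where $E=(E_p)$ is an increasing filtration with $\dim E_p = \dim V - f^p$. In a basis adapted to $E$, a flag lies in $\Ab_E$ when its period matrix can be reduced to block triangular form with identity blocks on the diagonal. The remaining entries identify $\Ab_E$ with a complex Euclidean space.

\begin{example}
For a family of curves of genus $g$, one choice of symplectic basis brings all the period matrices to the form $(\mathrm{Id}_g, Z)$ with $Z$ in the Siegel upper half space. So $X$ lies in an affine chart. After a Cayley transform, which is a change of chart, $X$ is bounded.
\end{example}

In higher weight the period domain usually contains compact complex submanifolds, and then it lies in no affine chart. Period maps are transverse to these submanifolds, and in 1970 Griffiths conjectured that their images behave as in the example.

\begin{conjecture}\label{conj:griffiths}\cite[Conjecture 10.1]{G1970}
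The periods of an algebraic family of polarized projective manifolds admit a simultaneous normalization: the period image lies in a bounded domain in a complex Euclidean space.
\end{conjecture}

Our wording follows the account in~\cite{LS2015}. The conclusion can be read in more than one way, so we separate three properties.

\begin{definition} The period image $X$
\begin{enumerate}
\item is \emph{normalizable} if it is contained in an affine chart of $\Fc$,
\item is \emph{boundedly normalizable} if it is relatively compact in an affine chart of $\Fc$,
\item \emph{has a bounded realization} if there is an injective map $j : X \rightarrow \Cb^N$ with bounded image such that $j \circ \Phi$ is holomorphic.
\end{enumerate}
\end{definition}

The second property implies the other two. Each big Schubert cell in the compact dual of the period domain lies in an affine chart of $\Fc$, so the use of $\Fc$ in place of the compact dual only makes (1) and (2) easier to satisfy. We will show that the conjecture fails under all three readings.

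\begin{theorem}\label{thm:main}
The period image of the family of smooth quintic surfaces in $\Pb^3$ is not normalizable and has no bounded realization.
\end{theorem}

Theorem~\ref{thm:main} is the case $(n,d)=(2,5)$ of Corollary~\ref{cor:hypersurfaces} and Theorem~\ref{thm:liouville} below.

\subsection{Arithmetic monodromy}

Let $\Hbf \leq \GL(V)$ be the identity component of the Zariski closure of $\Gamma$, and let $H$ be the identity component of the Lie group $\Hbf(\Rb)$. The group $H$ is semisimple and $X$ lies in a single $H$-orbit, see Theorem~\ref{thm:structure}. We say that the variation has \emph{Hermitian type} if the stabilizer in $H$ of a point of $X$ is a maximal compact subgroup. The orbit is then a Hermitian symmetric space.

When the monodromy group is arithmetic, or more generally a lattice, periods can be normalized only in this classical situation.

\begin{theorem}\label{thm:lattice}(see Section~\ref{sec:lattice} below)
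Suppose $\Gamma \cap H$ is a lattice in $H$. Then the following are equivalent:
\begin{enumerate}
\item $X$ is boundedly normalizable,
\item $X$ is normalizable,
\item for the Pl\"ucker embedding $\Fc \subset \Pb\big(\bigotimes_p \wedge^{f^p} V\big)$, some homogeneous polynomial of positive degree has no zero on $X$,
\item the variation has Hermitian type.
\end{enumerate}
\end{theorem}

For $n \geq 1$ and $d \geq 3$, let $S_{n,d}$ be the space of smooth hypersurfaces of degree $d$ in $\Pb^{n+1}$. Let $X_{n,d}$ be the period image of their primitive middle cohomology.

\begin{corollary}\label{cor:hypersurfaces}
If $\lfloor n/2 \rfloor (d-2) \leq 2$, then $X_{n,d}$ is boundedly normalizable. In all other cases $X_{n,d}$ is not normalizable.
\end{corollary}

So the periods can be normalized for plane curves, for cubics of dimension at most five, for quartic surfaces and threefolds, and for no other pair $(n,d)$.

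\subsection{Bounded holomorphic functions}

Theorem~\ref{thm:lattice} leaves room for a bounded realization by transcendental functions. The map $\Phi$ factors through the \emph{monodromy cover} $\wh{S} \rightarrow S$, the connected regular cover with deck group $\Gamma$. So such a realization would produce bounded holomorphic functions on $\wh{S}$.

\begin{theorem}\label{thm:liouville}(see Section~\ref{sec:liouville} below)
Suppose $n=2m$ and the sum of Hodge numbers
\begin{align*}
r = h^{m+1,m-1} + h^{m+3,m-3} + h^{m+5,m-5} + \cdots
\end{align*}
of a smooth hypersurface of degree $d$ in $\Pb^{n+1}$ is even and positive. Then every bounded holomorphic function on the monodromy cover of $S_{n,d}$ is constant, and $X_{n,d}$ has no bounded realization.
\end{theorem}

\begin{remark} \
\begin{enumerate}
\item For surfaces $r = \binom{d-1}{3}$, so the theorem applies to each $d \geq 5$ which is not divisible by $4$. It also applies to the Calabi--Yau family of sextic fourfolds, where $r=426$.
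\item The parity assumption cannot simply be dropped. For quartic surfaces $r=1$ and the period image is boundedly normalizable.
\item The statement concerns the monodromy cover, and not the universal cover. Griffiths~\cite{G1971} proved that every smooth variety has a Zariski open subset whose universal cover is a bounded domain.
\end{enumerate}
\end{remark}

\subsection{Arbitrary monodromy}

The next two results make no assumption on the covolume of $\Gamma$. The first shows that in odd weight a single node can prevent normalization.

\begin{theorem}\label{thm:node}(see Section~\ref{sec:node} below)
Suppose $S$ is a curve, $n=2m+1$, $f^{m+2} \neq 0$, and $\Gamma$ acts irreducibly on $V$. Assume that the monodromy around some puncture of $S$ is a non-trivial transvection. Then for every subspace $E \subset V$ of codimension $f^{m+2}$ there is some $F \in X$ with $F^{m+2} \cap E \neq 0$. In particular, $X$ is not normalizable.
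\end{theorem}

This applies to the mirror quintic family, whose monodromy group is thin by a theorem of Brav and Thomas~\cite{BT2014}. Over a compact base there is instead a numerical obstruction. Let $\hL$ be the Lie algebra of $H$. It defines a variation of Hodge structure of weight zero on $S$, whose Hodge bundles we denote by $F^j\hL$.

\begin{theorem}\label{thm:nef}(see Section~\ref{sec:norm} below)
Suppose $S$ is projective and $X$ is normalizable. Then the vector bundle $F^1\hL$ is nef. In particular, if $n=2m+1$ and $\Hbf = \Sp(V)$, then the middle Hodge bundle $F^{m+1}/F^{m+2}$ is nef.
\end{theorem}

We do not classify the normalizable variations with thin monodromy. We also do not decide whether the non-normalizable $X_{n,d}$ outside Theorem~\ref{thm:liouville} have bounded realizations.

\subsection{Dual sets}

Our approach comes from Zimmer's work~\cite{Z2018} on open sets $\Omega$ which are bounded in an affine chart of a flag manifold. He studies $\Omega$ through its dual set $\Omega^*$, which parametrizes the Schubert hypersurfaces disjoint from $\Omega$. The dual set is compact, it is invariant, and it spans a suitable irreducible representation. Cross ratios against it therefore define an invariant metric. He then rules out co-compact actions by means of a projection whose fibers fit in no affine chart.

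A period image is far from open, but we will see that its dual set has the same three properties as soon as it is non-empty. Theorem~\ref{thm:node} comes from the spanning property, and Theorem~\ref{thm:nef} from the infinitesimal form of Zimmer's metric. In Theorem~\ref{thm:lattice} the projection is the one from the $H$-orbit of $X$ to the symmetric space of $H$. The set $X$ does not contain the fibers of this projection, and the main step is to show that they nevertheless avoid a hyperplane if $X$ does.

For Theorem~\ref{thm:liouville} we replace the dual set by another compact invariant family, the pluriharmonic functions bounded by one, and adapt an argument of Lin~\cite{L1988}. The new ingredient is an anti-holomorphic symmetry of $\wh{S}$ which commutes with $\Gamma$.

\section{Earlier work on boundedness of periods}

In this section we describe the results closest to ours.

\subsection{Period domains}

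The compact submanifolds of period domains and the negative curvature in horizontal directions were studied by Griffiths and Schmid~\cite{GS1969}. The negative curvature gives period maps many of the properties of maps into bounded domains. Conjecture~\ref{conj:griffiths} should not be confused with Griffiths' conjecture that the image of $S$ in an arithmetic quotient of the period domain is quasi-projective. That conjecture was proved by Bakker, Brunebarbe, and Tsimerman~\cite{BBT2023}.

A proof of Conjecture~\ref{conj:griffiths} was announced by Liu and Shen~\cite{LS2015}. Our results contradict that statement, and also the weaker statement that the period image always lies in a big Schubert cell. Sections~\ref{sec:lattice}, \ref{sec:liouville}, and~\ref{sec:node} give three different counterarguments, none of which uses the other two.

\subsection{Lyapunov exponents}

Eskin, Kontsevich, M\"oller, and Zorich~\cite{EKMZ2018} bounded sums of Lyapunov exponents from below by degrees of Hodge bundles. The defect in their inequality counts the points where $F^p$ fails to be transverse to a typical flat subspace. Daniel and Deroin~\cite{DD2019} related the case of equality to the limit set of the monodromy group. The principle that a large limit set forces non-transversality is present in these papers, and it is the closest precedent we know for Theorem~\ref{thm:lattice}.

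In the other direction, Filip~\cite{F2021} showed that for the mirror quintic the middle step $F^2$ stays transverse to certain real Lagrangian planes. So $m+2$ cannot be replaced by $m+1$ in Theorem~\ref{thm:node}.

\subsection{Liouville coverings}

Lyons and Sullivan~\cite{LS1984} and Lin~\cite{L1988} proved Liouville theorems for nilpotent covers by showing that central deck transformations act trivially on bounded harmonic or holomorphic functions. The deck groups in Theorem~\ref{thm:liouville} are lattices in simple Lie groups, so those theorems do not apply, but their method will.

\section{Monodromy groups}

Fix a point $F_o \in X$ with Hodge decomposition $V = \bigoplus H^{p,q}$, and let $\Gamma_0 = \Gamma \cap H$. Then $\Gamma_0$ has finite index in $\Gamma$, and all of its finite index subgroups are Zariski dense in $\Hbf$. We will use the following standard consequences of the theorem of the fixed part, see~\cite[Section 7]{S1973}, \cite{A1992}, and~\cite[Chapter III]{GGK2012}.

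\begin{theorem}\label{thm:structure} With the notation above:
\begin{enumerate}
\item $\Hbf$ is semisimple.
\item $\hL$ is a Hodge substructure of $\End(V_{\Rb})$ for the Hodge structure defined by any point of $X$.
\item $X \subset H \cdot F_o$.
\end{enumerate}
\end{theorem}

Thus $\hL_{\Cb} = \bigoplus_j \hL^j$, where $\hL^j$ consists of the elements which map each $H^{p,q}$ into $H^{p+j,q-j}$, and $\overline{\hL^j} = \hL^{-j}$. The stabilizer of $F_o$ in $\Hbf$ has Lie algebra $\bigoplus_{j \geq 0} \hL^j$, so it is parabolic. Conjugation by the Weil operator acts on $\hL^j$ by $(-1)^j$, and it is a Cartan involution of $\hL$ because $Q$ is a polarization. So we have a Cartan decomposition $\hL = \kL \oplus \pL$ with
\begin{align*}
\kL_{\Cb} = \bigoplus_{j \text{ even}} \hL^j \quad \text{and} \quad \pL_{\Cb} = \bigoplus_{j \text{ odd}} \hL^j.
\end{align*}
Let $K \leq H$ be the corresponding maximal compact subgroup, which is connected.

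\begin{proposition}\label{prop:fiber}
The orbit $K \cdot F_o$ is a compact connected complex submanifold of $\Fc$. Moreover, the following are equivalent:
\begin{enumerate}
\item $K \cdot F_o$ is a point,
\item $\hL^j = 0$ for all even $j \neq 0$,
\item the variation has Hermitian type.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify the tangent space of $\Hbf \cdot F_o$ at $F_o$ with $\bigoplus_{j<0} \hL^j$. The tangent space of $K \cdot F_o$ is the projection of $\kL$ to this sum. If $j<0$ is even and $v \in \hL^j$, then $v + \overline{v} \in \kL$ projects to $v$. So the tangent space of $K \cdot F_o$ is the complex subspace $\bigoplus_{j<0 \text{ even}} \hL^j$. Since $K$ acts holomorphically, this proves the first assertion and the equivalence of (1) and (2).

The stabilizer of $F_o$ in $H$ is compact, because it preserves the Hodge norm, and its Lie algebra is $\hL \cap \hL^0 \subset \kL$. If (1) holds, then it contains $K$ and so equals $K$. If (3) holds, then it has the same dimension as $K$, which gives (2).
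\end{proof}

\begin{proposition}\label{prop:HC}
If the variation has Hermitian type, then $X$ is boundedly normalizable.
\end{proposition}

\begin{proof}
In this case $\kL_{\Cb} = \hL^0$. The spaces $\pL^{\pm} = \bigoplus_{\pm j > 0} \hL^j$ are complex conjugate, $K$-invariant, and isotropic for the Killing form, and $\pL_{\Cb} = \pL^+ \oplus \pL^-$. They make $H/K$ a Hermitian symmetric space. By the Harish-Chandra embedding theorem~\cite[Chapter VIII, Section 7]{H1978}, there is a compact set $B \subset \pL^-$ such that
\begin{align*}
H \subset \exp(B) \, K_{\Cb} \exp(\pL^+).
\end{align*}
Since $K_{\Cb}\exp(\pL^+)$ fixes $F_o$, Theorem~\ref{thm:structure} gives $X \subset \exp(B) \cdot F_o$. Let $E_p = \bigoplus_{a<p} H^{a,n-a}$. Then $F_o \in \Ab_E$ and $\exp(\pL^-)$ preserves $E$. So $\exp(B) \cdot F_o$ is a compact subset of $\Ab_E$.
\end{proof}

\subsection{Hypersurfaces}\label{subsec:hypersurfaces}

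Let $Y \subset \Pb^{n+1}$ be a smooth hypersurface of degree $d \geq 3$ with hyperplane class $\lambda$, and let $V_{\Zb}$ be the primitive part of $H^n(Y,\Zb)$. By Griffiths' residue calculus~\cite{G1969}, the Hodge numbers of $V$ are
\begin{align}\label{eq:hodge_numbers}
h^{n-q,q} = c_{(q+1)d-n-2}, \quad \text{where} \quad \sum_k c_k t^k = (1+t+\dots+t^{d-2})^{n+2}.
\end{align}

When $n=2m$, the \emph{real spinor norm} is the homomorphism $\theta : \mathrm{O}(V_{\Rb}) \rightarrow \{\pm 1\}$ which sends the reflection in a non-isotropic vector $v$ to the sign of $(-1)^m (v \cdot v)$. Here $v \cdot v$ is the self-intersection number. With this convention, reflections in vanishing cycles have spinor norm one. The next theorem is due to Beauville, and builds on work of Ebeling and Janssen.

\begin{theorem}\cite{B1986}\label{thm:beauville}
The monodromy group $\Gamma$ of the family over $S_{n,d}$ has finite index in $\Aut(V_{\Zb},Q)$. If $n=2m$, then $\Gamma$ consists of the restrictions to $V_{\Zb}$ of the isometries $g$ of $H^n(Y,\Zb)$ with $g(\lambda^m) = \lambda^m$ and $\theta(g|_{V_{\Rb}}) = 1$.
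\end{theorem}

\section{The dual set of a period image}\label{sec:dual}

Suppose $U$ is a finite dimensional rational representation of $\GL(V)$ and $\iota : \Fc \rightarrow \Pb(U)$ is an equivariant holomorphic map. We will use the maps $F \mapsto \wedge^{f^p} F^p$, the Pl\"ucker embedding $F \mapsto \bigotimes_p \wedge^{f^p} F^p$, and the tensor powers of the latter.

Let $W \subset U$ be the linear span of the lines $\iota(F)$ with $F \in X$. Following~\cite[Section 5]{Z2018}, define the \emph{dual set}
\begin{align*}
X^* := \{ [\xi] \in \Pb(W^*) : \xi \text{ is non-zero on } \iota(F) \text{ for every } F \in X \}.
\end{align*}
Unlike Zimmer, we allow all hyperplanes and not just the Schubert ones.

If $E \subset V$ has codimension $f^p$ and $e$ spans its top exterior power, then $F^p \oplus E = V$ exactly when the functional $w \mapsto w \wedge e$ is non-zero on $\wedge^{f^p}F^p$. Taking the product over $p$, we see that the complement of an affine chart is a hyperplane section for the Pl\"ucker embedding. In particular, if $X$ is normalizable, then its dual set for this embedding is non-empty.

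The following is our counterpart to~\cite[Lemmas 4.7 and 5.1]{Z2018}.

\begin{lemma}\label{lem:dual} With the notation above:
\begin{enumerate}
\item $W$ is an irreducible representation of $\Hbf$.
\item $X^*$ is compact and $\Gamma$-invariant.
\item If $X^*$ is non-empty, then it is not contained in a finite union of proper projective subspaces of $\Pb(W^*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $W$ is invariant under $\Gamma$, and hence under $\Hbf$. Since $X \subset \Hbf \cdot F_o$, it is generated as a representation by the line $\iota(F_o)$. This line is fixed by a parabolic subgroup of $\Hbf$. A finite dimensional representation of a connected semisimple group which is generated by a highest weight vector is irreducible, so (1) holds.

The invariance of $X^*$ follows from that of $X$. Suppose $\xi_k \rightarrow \xi \neq 0$ in $W^*$ with $[\xi_k] \in X^*$. On a small ball in $\wt{S}$, lift $\iota \circ \Phi$ to a holomorphic map $w$ with values in $W \setminus \{0\}$. The functions $\xi_k \circ w$ have no zeros. By Hurwitz's theorem, $\xi \circ w$ either has no zeros or vanishes identically. In the second case $\xi$ vanishes on all of $\iota(X)$, because $\wt{S}$ is connected. This is impossible since $\iota(X)$ spans $W$. So $[\xi] \in X^*$, which proves (2).

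Finally, suppose $[\xi] \in X^*$ and $X^*$ lies in a finite union of proper subspaces. This union contains $\Gamma_0 \cdot [\xi]$, and so it contains $\Hbf \cdot [\xi]$. The latter is an irreducible variety, so it lies in one of the subspaces. This contradicts the irreducibility of $W^*$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lattice}}\label{sec:lattice}

We first promote invariance under $\Gamma$ to invariance under $H$ on part of the dual set. This use of ergodicity is a familiar device in the rigidity theory of lattices, going back to Mostow and Margulis.

\begin{proposition}\label{prop:orbit}
Suppose $\Gamma_0$ is a lattice in $H$. If $X^*$ is non-empty, then it contains an orbit of $H$.
\end{proposition}

\begin{proof}
Let $H' \leq H$ be the product of the non-compact simple factors. We claim that $\Gamma_0 H'$ is dense in $H$. Let $L$ be its closure. The Lie algebra $\lL$ of $L$ is normalized by $\Gamma_0$, so it is an ideal of $\hL$ by Zariski density. Since $L/H'$ is compact, $L$ has finitely many components. So a finite index subgroup of $\Gamma_0$ lies in the identity component of $L$ and acts trivially on $\hL/\lL$. By Zariski density again, $H$ acts trivially on $\hL/\lL$. As $\hL$ is semisimple, $\lL = \hL$ and the claim follows.

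Pick $Z \in \pL$ with a non-zero component in each non-compact simple ideal of $\hL$, and let $a = \exp(Z)$. By the Mautner phenomenon~\cite{M1966}, a vector in a unitary representation of $H$ which is fixed by $a$ is fixed by $H'$. So an $a$-invariant function in $L^2(\Gamma_0 \backslash H)$ lifts to a function on $H$ which is left invariant under $\Gamma_0$ and under the normal subgroup $H'$. By the claim it is constant. Thus right translation by $a$ is ergodic on $\Gamma_0 \backslash H$. By Birkhoff's theorem, we can fix $g \in H$ such that the sequence $(\Gamma_0 g a^k)_{k \geq 0}$ visits every non-empty open set infinitely often.

Now fix $[\xi] \in X^*$. Since $Z \in \pL$, the action of $a$ on $W^*$ is diagonalizable with positive eigenvalues. So the limit
\begin{align*}
[\eta] := \lim_{k \rightarrow \infty} a^{-k} g^{-1} [\xi]
\end{align*}
exists in $\Pb(W^*)$. Given $h \in H$, choose $k_i \rightarrow \infty$ and $\gamma_i \in \Gamma_0$ with $\gamma_i g a^{k_i} \rightarrow h$. Then
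\begin{align*}
\gamma_i [\xi] = \left( \gamma_i g a^{k_i} \right) \left( a^{-k_i} g^{-1} [\xi] \right) \rightarrow h[\eta].
\end{align*}
By Lemma~\ref{lem:dual}, $h[\eta] \in X^*$. So $H \cdot [\eta] \subset X^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Clearly (1) implies (2). We saw in Section~\ref{sec:dual} that (2) implies (3), and (4) implies (1) by Proposition~\ref{prop:HC}.

Suppose (3) holds for a polynomial of degree $k$, and let $\iota$ be the $k$-th tensor power of the Pl\"ucker embedding. Then $X^*$ is non-empty, and by Proposition~\ref{prop:orbit} it contains an orbit $H \cdot [\eta]$. For each $h \in H$ the functional $h^{-1}\eta$ is non-zero on $\iota(F_o)$. In other words,
\begin{align*}
\iota(H \cdot F_o) \subset \Pb(W) \setminus \Pb(\ker \eta).
\end{align*}
So $\iota$ embeds the compact connected complex manifold $K \cdot F_o$ into a complex affine space. By the maximum principle $K \cdot F_o$ is a point, and (4) follows from Proposition~\ref{prop:fiber}.
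\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hypersurfaces}]
Let $m = \lfloor n/2 \rfloor$. The form $Q$ identifies the Lie algebra of $\Aut(V,Q)$ with $\Sym^2 V$ when $n$ is odd and with $\wedge^2 V$ when $n$ is even. Under this identification the product of $H^{p,n-p}$ and $H^{p',n-p'}$ has degree $j = p+p'-n$. By Equation~\eqref{eq:hodge_numbers},
\begin{align*}
h^{m+2,m-1} &= c_{m(d-2)-3}, & h^{m+1,m} &= c_{(m+1)(d-2)-1} > 0 & &\text{if } n = 2m+1, \\
h^{m+1,m-1} &= c_{m(d-2)-2}, & h^{m,m} &= c_{(m+1)(d-2)} > 0 & &\text{if } n = 2m.
\end{align*}
Also $c_k = 0$ for $k<0$, $c_0 = 1$, and $c_k \geq 2$ for $0<k<(n+2)(d-2)$.

Suppose $m(d-2) \leq 2$. If $n$ is odd, then $H^{p,n-p}=0$ for $p \geq m+2$. If $n$ is even, then the same is true and $h^{m+1,m-1} \leq 1$. In both cases $\hL^j = 0$ for $j \geq 2$. So $X_{n,d}$ is boundedly normalizable by Propositions~\ref{prop:fiber} and~\ref{prop:HC}.

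Suppose $m(d-2) \geq 3$. If $n$ is even, then $Q$ is indefinite and $\dim V \geq 5$. So for either parity $\Aut(V_{\Rb},Q)$ is non-compact with simple Lie algebra. By Theorem~\ref{thm:beauville} and the theorem of Borel and Harish-Chandra, $\Gamma$ is a lattice in this group. By the Borel density theorem, $\Hbf$ is $\Sp(V)$ or $\SO(V)$. Then $\hL^2$ contains $H^{m+2,m-1} \otimes H^{m+1,m}$ when $n$ is odd, and $\wedge^2 H^{m+1,m-1}$ when $n$ is even. These spaces are non-zero. So the variation does not have Hermitian type, and Theorem~\ref{thm:lattice} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:liouville}}\label{sec:liouville}

We begin with a general criterion. Its proof is Lin's argument for central deck transformations~\cite{L1988}, applied to a map which reverses the complex structure.

\begin{proposition}\label{prop:central}
Suppose $S$ is a smooth connected quasi-projective variety and $\wh{S} \rightarrow S$ is a connected regular cover with deck group $\Gamma$. If there is an anti-holomorphic map $\sigma : \wh{S} \rightarrow \wh{S}$ which commutes with every element of $\Gamma$, then every bounded holomorphic function on $\wh{S}$ is constant.
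\end{proposition}

\begin{proof}
Let $\mathcal{B}$ be the set of pluriharmonic functions $u : \wh{S} \rightarrow [-1,1]$. This family is equicontinuous, and it is compact for locally uniform convergence. It is preserved by composition with $\sigma$ and with elements of $\Gamma$. Define
\begin{align*}
\rho(x) = \max_{u \in \mathcal{B}} \big( u(\sigma x) - u(x) \big).
\end{align*}
Then $\rho$ is continuous and $0 \leq \rho \leq 2$. As a continuous supremum of pluriharmonic functions, it is plurisubharmonic. Since $\sigma$ commutes with $\Gamma$, the function $\rho$ is $\Gamma$-invariant and descends to $S$. A bounded plurisubharmonic function on $S$ extends to a plurisubharmonic function on a smooth compactification. So $\rho$ is equal to a constant $c \geq 0$.

Fix $x_0 \in \wh{S}$ and $u_0 \in \mathcal{B}$ with $u_0(\sigma x_0) - u_0(x_0) = c$. The pluriharmonic function $u_0 \circ \sigma - u_0$ attains its maximum at $x_0$, so it is identically $c$. Then $u_0 \circ \sigma^k = u_0 + kc$ for all $k \geq 1$. Since $u_0$ is bounded, $c=0$.

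Thus $u \circ \sigma \leq u$ for all $u \in \mathcal{B}$, and replacing $u$ by $-u$ gives $u \circ \sigma = u$. If $f$ is a bounded holomorphic function, then applying this to multiples of its real and imaginary parts gives $f = f \circ \sigma$. So $f$ is both holomorphic and anti-holomorphic, and hence constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
Let $S = S_{n,d}$. For $s \in S$, let $Y_s$ be the corresponding hypersurface and let $P_s \subset H^n(Y_s,\Zb)$ be the primitive lattice. As base point take a hypersurface $s_0$ with real coefficients, for instance the Fermat hypersurface. So $V_{\Zb} = P_{s_0}$. Define
\begin{align*}
\mathcal{M} = \{ (s,\varphi) : s \in S \text{ and } \varphi : P_s \rightarrow V_{\Zb} \text{ is an isometry} \}.
\end{align*}
This is a covering space of $S$, on which $\Aut(V_{\Zb},Q)$ acts by post-composition. The connected component of $(s_0,\mathrm{id})$ is the monodromy cover $\wh{S}$, and its fiber over $s_0$ is $\{ (s_0,\gamma) : \gamma \in \Gamma\}$.

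Let $\overline{s}$ be the hypersurface obtained by conjugating the coefficients of $s$. Conjugation of coordinates gives an anti-holomorphic diffeomorphism $\kappa_s : Y_s \rightarrow Y_{\overline{s}}$ which depends continuously on $s$. It preserves orientation, since $n$ is even, and $\kappa_s^*\lambda = -\lambda$. So
\begin{align*}
g_s := (-1)^m \kappa_s^* : H^n(Y_{\overline{s}},\Zb) \rightarrow H^n(Y_s,\Zb)
\end{align*}
is an isometry which takes $\lambda^m$ to $\lambda^m$ and $P_{\overline{s}}$ to $P_s$. Define $\sigma : \mathcal{M} \rightarrow \mathcal{M}$ by
\begin{align*}
\sigma(s,\varphi) = (\overline{s}, \varphi \circ g_s).
\end{align*}
This is a continuous lift of $s \mapsto \overline{s}$, so it is anti-holomorphic. It acts by pre-composition, so it commutes with $\Aut(V_{\Zb},Q)$.

We claim that $\sigma$ preserves the component $\wh{S}$. Let $g$ be the restriction of $g_{s_0}$ to $V_{\Zb}$. Since $\sigma(s_0,\mathrm{id}) = (s_0,g)$, we need to show that $g \in \Gamma$. By Theorem~\ref{thm:beauville}, it is enough to check that $\theta(g)=1$.

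Write $V_{\Rb} = V^+ \oplus V^-$, where the complexification of $V^+$ is the sum of the $H^{p,q}$ of $Y_{s_0}$ with $p-m$ even, and that of $V^-$ is the sum of those with $p-m$ odd. These two spaces are orthogonal and $\dim V^- = 2r$. By the Hodge--Riemann relations, $(-1)^m(v \cdot v)$ is positive definite on $V^+$ and negative definite on $V^-$. Since $\kappa_{s_0}$ is an anti-holomorphic involution of $Y_{s_0}$, the complex linear extension of $g$ is an involution which exchanges $H^{p,q}$ and $H^{q,p}$. So $g$ preserves $V^+$ and $V^-$, and it has trace zero on $V^-$. Hence $g$ is a product of some reflections in vectors of $V^+$ and exactly $r$ reflections in vectors of $V^-$. Therefore
\begin{align*}
\theta(g) = (-1)^r = 1,
\end{align*}
which proves the claim.

By Proposition~\ref{prop:central}, every bounded holomorphic function on $\wh{S}$ is constant. If $j$ were a bounded realization of $X_{n,d}$, then the coordinates of $j \circ \Phi$ would descend to such functions, and so $X_{n,d}$ would be a point. Then $\Gamma$ would preserve a Hodge norm and be finite. But $r>0$ and $h^{m,m}>0$, so $Q$ is indefinite of rank at least five, and $\Gamma$ is infinite by Theorem~\ref{thm:beauville}. So there is no bounded realization.
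\end{proof}

\section{Proof of Theorem~\ref{thm:node}}\label{sec:node}

Let $k = f^{m+2}$ and $\iota(F) = \wedge^k F^{m+2}$. If the theorem fails, then the dual set $X^*$ for this map is non-empty. We assume this and derive a contradiction.

Let $t = e^{2\pi i z}$ be a coordinate at the puncture, where $z$ ranges over an upper half plane, and lift this half plane to $\wt{S}$. Then $\Phi(z+1) = \exp(N)\Phi(z)$ for a real endomorphism $N$ of rank one with $N^2=0$. By Schmid's theorems~\cite[Theorems 4.9 and 6.16]{S1973},
\begin{align*}
\Phi(z) = \exp(zN)\Psi(t)
\end{align*}
where $\Psi$ is holomorphic at $t=0$. Moreover $N\Psi^p(0) \subset \Psi^{p-1}(0)$, and $\Psi(0)$ forms a mixed Hodge structure with the weight filtration of $N$. The lowest non-zero step of the weight filtration is the line $\im N$, in weight $n-1 = 2m$. So this line has type $(m,m)$ and
\begin{align}\label{eq:kills}
N \Psi^{m+2}(0) \subset \im N \cap \Psi^{m+1}(0) = 0.
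\end{align}

For $t$ near zero, let $A(t)$ be a holomorphic generator of $\wedge^k \Psi^{m+2}(t)$. Let $N$ act on $\wedge^k V$ as a derivation, and put $B(t) = NA(t)$. This action has square zero, since $N$ has rank one and $N^2=0$. So $\iota(\Phi(z))$ is spanned by
\begin{align*}
A(t) + zB(t).
\end{align*}
Comparing $z$ with $z+1$ shows that $A(t), B(t) \in W$ for $t \neq 0$, and hence also for $t=0$. By Equation~\eqref{eq:kills}, $B(0)=0$.

We claim that $B$ is not identically zero. Otherwise $N$ annihilates $\iota \circ \Phi$ on an open subset of $\wt{S}$, and hence everywhere. Then $N F^{m+2} \subset F^{m+2}$ for all $F \in X$. The line $\im N$ is real and $F^{m+2} \cap \overline{F^{m+2}} = 0$, so in fact $NF^{m+2} = 0$. Thus the spaces $F^{m+2}$ with $F \in X$ span a non-zero $\Gamma$-invariant subspace of $\ker N$. This contradicts irreducibility.

Fix $t_0$ with $B(t_0) \neq 0$. By Lemma~\ref{lem:dual} part (3), there is some $[\xi] \in X^*$ with $\xi(A(0)) \neq 0$ and $\xi(B(t_0)) \neq 0$. So
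\begin{align*}
\xi(A(t)) = \alpha + O(t) \quad \text{and} \quad \xi(B(t)) = \beta t^s + O(t^{s+1})
\end{align*}
for some $\alpha,\beta \neq 0$ and $s \geq 1$. By the definition of $X^*$, the function
\begin{align*}
\psi(z) = \xi\big(A(e^{2\pi i z})\big) + z \, \xi\big(B(e^{2\pi i z})\big)
\end{align*}
has no zeros when the imaginary part of $z$ is large.

For a positive integer $\ell$, let
\begin{align*}
z_\ell = \ell + \frac{i \log \ell}{2\pi s}.
\end{align*}
Then $e^{2\pi i(z_\ell + w)} = \ell^{-1/s} e^{2\pi i w}$ and $z_\ell/\ell \rightarrow 1$. So
\begin{align*}
\lim_{\ell \rightarrow \infty} \psi(z_\ell + w) = \alpha + \beta e^{2\pi i s w}
\end{align*}
locally uniformly in $w \in \Cb$. The limit has zeros and is not identically zero. This contradicts Hurwitz's theorem and completes the proof.

\section{An invariant norm}\label{sec:norm}

Suppose $X$ is normalizable and $\iota$ is the Pl\"ucker embedding, so that $X^*$ is non-empty. The orbit $M = \Hbf \cdot F_o$ is a $\Gamma$-invariant complex submanifold of $\Fc$ which contains $X$, and $\iota$ embeds it into $\Pb(W)$. The bundle $\Phi^* TM$ descends to a holomorphic vector bundle on $S$, namely
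\begin{align*}
\mathcal{T} = \hL_{\Cb} / F^0\hL.
\end{align*}
The Killing form identifies $\mathcal{T}^*$ with $F^1\hL$.

For $F \in X$ and $v \in T_F M$, write $\iota(F) = [w]$ and represent $d\iota(v)$ by the curve $\epsilon \mapsto [w + \epsilon w']$ with $w' \in W$. Define
\begin{align*}
\norm{v} = \max_{[\xi],[\eta] \in X^*} \abs{ \frac{\xi(w')}{\xi(w)} - \frac{\eta(w')}{\eta(w)} }.
\end{align*}
The expression inside the absolute value is the derivative of $\log(\xi/\eta)$ in the direction $d\iota(v)$, so it does not depend on the choices. This is the infinitesimal version of the cross ratio metrics of Dubois~\cite{D2009} and Zimmer~\cite[Section 5]{Z2018}.

\begin{proposition}\label{prop:norm}
The function $\norm{\cdot}$ defines a continuous norm on $\mathcal{T}$. Moreover, $\log \norm{\cdot}$ is plurisubharmonic on the complement of the zero section.
\end{proposition}

\begin{proof}
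By Lemma~\ref{lem:dual} the set $X^*$ is compact and $\Gamma$-invariant. So $\norm{\cdot}$ is a continuous semi-norm on $\Phi^*TM$ which descends to $\mathcal{T}$. If $\norm{v}=0$, then there is some $c \in \Cb$ with $\xi(w' - cw) = 0$ for all $[\xi] \in X^*$. Since $X^*$ spans $W^*$, we have $w' = cw$. So $d\iota(v)=0$, and hence $v=0$.

For fixed $\xi$ and $\eta$, the derivative of $\log(\xi/\eta)$ is a holomorphic function on the total space of $\Phi^*TM$. So $\log\norm{\cdot}$ is a continuous supremum of plurisubharmonic functions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nef}]
Suppose $C$ is a smooth projective curve, $\nu : C \rightarrow S$ is a morphism, and $L \subset \nu^*\mathcal{T}$ is a line subbundle. By Proposition~\ref{prop:norm}, $L$ has a continuous Hermitian metric for which $\log\norm{e}$ is subharmonic for every local holomorphic frame $e$. The curvature current of this metric is non-positive, so $\deg L \leq 0$. Dually, every quotient line bundle of $\nu^* F^1\hL$ has non-negative degree. This means that $F^1\hL$ is nef.

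Now suppose $n = 2m+1$ and $\Hbf = \Sp(V)$, and let $\mathcal{E} = F^{m+1}/F^{m+2}$. Under the identification $\hL_{\Cb} \cong \Sym^2 V$, the bundle $\Sym^2 \mathcal{E}$ is a direct summand of $F^1\hL/F^2\hL$. So if $L'$ is a quotient line bundle of $\nu^*\mathcal{E}$, then $L' \otimes L'$ is a quotient of $\nu^*F^1\hL$. Thus $\deg L' \geq 0$ and $\mathcal{E}$ is nef.
\end{proof}

\end{document}
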